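\documentclass{amsart}
\usepackage{enumitem}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\adj}{adj}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}

\title[Resolution and semistable reduction by stacks]{Resolution of singularities and semistable reduction by stacks in all residue characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove resolution of singularities for arithmetic schemes and semistable reduction over discrete valuation rings, in every dimension and every residue characteristic, provided the result is allowed to be an algebraic stack with finite stabilizers. Unlike alterations, our modifications are isomorphisms over the smooth locus. In particular, every smooth projective variety over a number field or a $p$-adic field is the generic fibre of a regular proper stack. We deduce that $\mathbb{Q}$-factorial projective models always exist, and that de Jong's semistable alteration of a smooth projective variety can be chosen finite and flat on the generic fibre.
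\end{abstract}
\maketitle

\section{Introduction}
The arithmetic of a smooth projective variety over a discretely valued field is usually studied through a model with mild singularities. Raynaud's comparison of the Picard functor with the N\'eron model \cite{raynaud} is sharpest for regular models, and the logarithmic criteria of Gabber and Lodh \cite{GL} start from a model that is regular or log smooth. The existence of such models is a central problem of the subject. In residue characteristic 0 it was settled by Hironaka \cite{hironaka} and by Kempf, Knudsen, Mumford and Saint-Donat \cite{KKMS}. In mixed characteristic, regular models are known for curves \cite{lipman}, for surfaces \cite{CP}, and for special classes such as semistable abelian varieties \cite{kunnemann} and torsors under abelian schemes \cite{raynaudquotient}. In general, one relies on the following substitute.

\begin{theorem}[de Jong \cite{dJ1}]\label{dejong}
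Let $X$ be an integral, projective and flat scheme over a complete discrete valuation ring $R$. There is an alteration $X'\to X$ such that $X'$ is projective and strictly semistable over a finite extension of $R$.
\end{theorem}

The price is that the variety has changed. Even when the generic fibre $Y$ of $X$ is smooth, the alteration need be neither birational nor finite over $Y$. In mixed characteristic, de Jong's equivariant theorem \cite{dJ2} yields a regular stack birational to $X$, but this stack differs from $X$ over an uncontrolled closed subset, which may meet $Y$. Temkin \cite{temkin} avoids such a subset, but only \'etale locally on the analytic generic fibre. Two questions remain:
\begin{enumerate}[label=\normalfont(\arabic*)]
\item Is $Y$ itself the generic fibre of a regular proper stack with finite stabilizers, and, after a finite extension, of a semistable one?
\item Can the alteration in Theorem \ref{dejong} be chosen finite over $Y$?
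\end{enumerate}

We show that the answer to both is yes. By a \emph{stacky modification} we mean a proper birational morphism from a quotient stack with finite diagonal; see \S\ref{conventions}.

\begin{theorem}\label{resolution}
Let $R$ be a field or an excellent Dedekind domain, $X$ an integral quasi-projective $R$-scheme, and $U\subset X$ a nonempty open subset that is smooth over $R$. There is a stacky modification $f:\X\to X$ such that
\begin{enumerate}[label=\normalfont(\roman*)]
\item $\X$ is regular
\item $f$ is an isomorphism over $U$
\item $f^{-1}(X\setminus U)$ is the support of a normal crossings divisor
\item the coarse space of $\X$ is projective over $X$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{semistable}
Let $R$ be an excellent discrete valuation ring and $X$ an integral, flat, quasi-projective $R$-scheme with smooth generic fibre. There are a discrete valuation ring $R'$ dominating $R$, with finite extension of fraction fields, and a stacky modification $f:\X\to X_{R'}$ such that
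\begin{enumerate}[label=\normalfont(\roman*)]
\item $\X$ is strictly semistable over $R'$
\item $f$ is an isomorphism over the smooth locus of $X_{R'}/R'$, in particular over the generic fibre
\item the coarse space of $\X$ is projective over $X_{R'}$.
\end{enumerate}
\end{theorem}

There is no restriction on the dimension, the residue characteristic or the residue field. These theorems answer question (1), and they have consequences in which no stack appears. The first one is to be compared with P\'epin's construction of semi-factorial models \cite{pepin}; the second one answers question (2).

\begin{corollary}\label{qfactorial}
Let $R$ be an excellent Dedekind domain and $X$ an integral, projective and flat $R$-scheme with smooth generic fibre. There is a projective morphism $X'\to X$, which is an isomorphism over the smooth locus of $X/R$, such that $X'$ is normal and $\mathbb{Q}$-factorial.
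\end{corollary}

\begin{corollary}\label{finitecover}
Let $Y$ be a smooth projective variety over the fraction field $K$ of an excellent discrete valuation ring. There are a finite extension $K'/K$ and a finite, flat, surjective morphism $Y'\to Y_{K'}$ such that $Y'$ is the generic fibre of a projective strictly semistable scheme.
\end{corollary}

We do not prove the classical conjectures, which ask for $\X$ to be a scheme. Nor do we claim that the stabilizers of $\X$ are reduced or linearly reductive. Over a field, more has recently been announced. Perry and Schreieder \cite{PS} sketch a proof of resolution by schemes over perfect fields whose characteristic is large compared with the dimension, and they report the release of an anonymous Lean project with a proof in every positive characteristic. We have not examined that project and use neither result. The interest of the present paper lies in the mixed characteristic case of Theorem \ref{resolution}, and in Theorem \ref{semistable}.

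The proof uses fibrations in curves, as do \cite{dJ1,AdJ,BP}. On $X$ itself such fibrations have singular fibres inside the smooth locus, and this is why those methods modify it. We fibre an ambient affine space instead, and we make every step equivariant for a group $G$ of translations that are small near the singularities of $X$. Equivariance has two effects. Since $G$ has an open orbit, the ambient space is left untouched over that orbit, which contains the smooth locus. Since $G$ moves $X$ in all normal directions, the strict transform of $X$ is automatically transversal in any equivariant resolution.

The difficulty is to resolve equivariantly, because the marked points and the covers used in stable reduction cannot be chosen invariant. We replace the marked points by their generic translates. We replace the covers by the moduli stack of branchvarieties of Alexeev and Knutson \cite{AK}, which makes the reduced fibre theorem canonical. This is the only place where stabilizers are introduced. It plays the role that the passage to reduced fibres by Kummer covers plays in \cite[\S4]{GL}.

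The paper is arranged as follows. In \S\ref{nodesection} we prove two local results on nodes, the main one being a criterion for a wild quotient to be nodal (Lemma \ref{quotient}). In \S\ref{equivariantsection} we show that every equivariant model of affine space is dominated by a tower of nodal fibrations (Theorem \ref{tower}); the key step is Proposition \ref{translate}. In \S\ref{slicesection} we cut this tower down to $X$, prove Theorems \ref{resolution} and \ref{semistable}, and give the applications.

\subsection{Conventions}\label{conventions}
Throughout, $R$ is a field or an excellent Dedekind domain and $S=\Spec(R)$. The letter $H$ denotes a finite product of general linear groups.

A \emph{stacky modification} of $X$ is a proper morphism $[Z/H]\to X$, with $Z$ a scheme, that is an isomorphism between dense open substacks. The stack $[Z/H]$ is regular, strictly semistable, etc., if $Z$ is. Its diagonal is affine and proper, hence finite. So it has a coarse space \cite{KM} and receives a finite surjective morphism from a scheme \cite[2.7]{EHKV}. Some power of any line bundle descends to the coarse space: locally on the latter there is a finite flat cover by a scheme, and one takes norms. We call a line bundle \emph{ample} if a power descends to an ample bundle.

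The \emph{normalized pullback} of a scheme is the normalization of the main component of the fibre product. We often use that a flat scheme of finite type over a normal base is normal if its generic fibre is normal and all its fibres are geometrically reduced.

A \emph{test ring} is a complete discrete valuation ring with algebraically closed residue field. For semistable vertex sets of analytic curves and the corresponding models, see \cite{BPR}.

\section{Nodes}\label{nodesection}

\subsection{Nodal morphisms}
Let $\OO_0$ be a test ring with uniformizer $\varpi$. A closed point of the special fibre of a flat $\OO_0$-scheme of finite type is \emph{toric} if its completed local ring is
\[ \OO_0[[s]]\qquad\text{or}\qquad\OO_0[[u,v,s]]/(uv-a)\quad\text{with }0\neq a\in\OO_0, \]
where $s$ is a finite set of variables.

\begin{definition}
Let $W^\circ\subset W$ be a dense open subscheme. A morphism $Z\to W$ is \emph{nodal} (relative to $W^\circ$) if, \'etale locally on $Z$, it is either smooth or of the form $\Spec(\OO_{W_1}[u,v]/(uv-a))\to W$, with $W_1$ smooth over $W$ and $a\in\OO(W_1)$ invertible over $W^\circ$.
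\end{definition}

\begin{lemma}\label{nodes}
\begin{enumerate}[label=\normalfont(\roman*)]
\item For $a\in\varpi\OO_0[[s]]$, the ring $\OO_0[[u,v,s]]/(uv-a)$ is toric if and only if $a$ is a nonzero constant times a unit. In particular, being toric is insensitive to extension of test rings.
\item Let $W$ be integral and noetherian, and let $Z\to W$ be flat, of finite type, and smooth over $W^\circ$. Assume that for every dominant morphism $\Spec(\OO_0)\to W$ from a test ring, all closed points of the special fibre of $Z\times_W\Spec(\OO_0)$ are toric. Then $Z\to W$ is nodal.
\item If $W$ is log regular with trivial locus $W^\circ$ and $Z\to W$ is nodal, then $Z$ is log regular with trivial locus $Z\times_WW^\circ$, and is log smooth over $W$.
\end{enumerate}
\end{lemma}
\begin{proof}
A toric ring is a domain, and each branch of its special fibre is the support of a principal divisor. Suppose $a=\varpi^eg$ with $g$ a nonunit prime to $\varpi$. Then the branch $V(\varpi,u)$ meets $V(v,g)$ in codimension 2 of the latter, so it is not the support of a principal divisor. This gives (i).

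In (ii), every point of $W$ is the centre of a test ring. So the singularities of the geometric fibres have the form $uv=0$. Lift \'etale coordinates on the singular locus of a fibre. This makes $Z$ locally a family of nodal curves over a smooth $W$-scheme, so \'etale locally $Z$ is $uv=a$ over a smooth $W$-scheme $W_1$ \cite[Tag 0CBY]{stacks}. Suppose that a component $E$ of $V(a)$ through the singular point in question does not lie over $W\setminus W^\circ$. Since $Z$ is smooth over $W^\circ$, so is $V(a)$, hence $E$ dominates $W$. Choose a dominant map from a test ring to $E$ centred at our point. Over this test ring, $a$ vanishes along a section through the point, contradicting (i).

In (iii), $a$ is a section of the log structure of $W_1$ by \cite[2.6]{niziol}. Hence $Z$ is locally a pullback of the multiplication map $\A^2\to\A^1$, which is log smooth and saturated. Now apply \cite[8.2]{kato}.
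\end{proof}

\subsection{A criterion for quotients}
Let $A$ be $\OO_0[[u]]$ or $\OO_0[[u,v]]/(uv-a)$ with $0\neq a\in\varpi\OO_0$, and let $\Gamma$ be a finite group of $\OO_0$-automorphisms of $A$. In the first case put $\xi_\sigma=\sigma u-u$. In the second case, assume $\sigma u=\alpha_\sigma u$ with $\alpha_\sigma\in A^*$, and put $\xi_\sigma=\alpha_\sigma-1$. Suppose that the action is extended to $B=A\otimes_{\OO_0}\OO_0[H]$ by $\sigma h=M_\sigma h$, where $h$ is the universal point of $H$ and $M_\sigma\in H(A)$.

The next result uses flat equivalence relations in the manner of \cite{raynaudquotient}. For groups of prime order there is a related criterion in \cite{KL}.

\begin{lemma}\label{quotient}
Let $A_1\subset\prod_{\sigma\in\Gamma}A$ be the $A$-subalgebra generated by $(\xi_\sigma)_\sigma$ and by the matrix entries of $(M_\sigma)_\sigma$. If $A_1$ is a free $A$-module, then the completed local rings of $B^\Gamma$ at the closed points lying over the closed point of $A^\Gamma$ are toric.
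\end{lemma}
\begin{proof}
We start with a general remark. Let $\Gamma$ act on a noetherian domain $B'$ that is finite over $B'^\Gamma$, and let $B'_1\subset\prod_\Gamma B'$ be the $B'$-algebra generated by the vectors $(\sigma b)_\sigma$, $b\in B'$. If $B'_1$ is free over $B'$, then $B'$ is flat over $B'^\Gamma$. Indeed, $\Spec(B'_1)$ is the union of the graphs of the elements of $\Gamma$, and it is finite and flat for both projections. Its fibre square is therefore the closure of its generic fibre, which shows that it is an equivalence relation. The claim follows from \cite[Exp. V, 4.1]{sga3}.

In the first case, $A=A^\Gamma[u]$ by Nakayama's lemma, so $B_1=A_1\otimes_AB$. Hence $B/\varpi$ is flat over $B^\Gamma/\varpi$, and the latter is regular because the former is.

In the second case, let $B'=B[w^{\pm1}]$ with $\sigma w=\alpha_\sigma w$. Its ring of invariants $E$ is graded by the degree in $w$. We have $E_0=B^\Gamma$, $u_0:=u/w\in E_{-1}$ and $v_0:=vw\in E_1$. Since $A=A^\Gamma[u,v]$, we get $B'_1=A_1\otimes_AB'$, so $B'$ is finite and flat over $E$. With $k$ the residue field, it follows that
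\[ \bar E:=E/(\varpi,u_0,v_0)\subset k[H][w^{\pm1}] \]
is a regular graded domain. It contains a unit of degree $|\Gamma|$, so the degrees occurring in it form a group $m\mathbb{Z}$ with $m>0$.

The nonzero space $\bar E_m$ is stable under right translation by $H(k)$, so it has no base points. After localizing $E_0$ at the given closed point, we therefore find a unit $\theta\in E_m$. Then $\bar E=\bar E_0[\theta^{\pm1}]$, and $\bar E_0$ is regular of dimension $n=\dim H$. Let $s_1,\dots,s_n\in E_0$ lift a regular system of parameters, and put $x=u_0^m\theta$ and $y=v_0^m/\theta$.

For $0<i<m$ we have $E_i=\varpi E_i+u_0E_{i+1}+v_0E_{i-1}$. Since $u_0v_0=a\in\varpi\OO_0$, this gives $u_0^iE_i\subset\varpi E_0+u_0^{i+1}E_{i+1}$. Hence $u_0E_1\subset(\varpi,x)$, and in the same way $v_0E_{-1}\subset(\varpi,y)$. So $\varpi,x,y,s_1,\dots,s_n$ generate the maximal ideal of $E_0$. The completion of $E_0$ is thus a quotient of the domain $\OO_0[[x,y,s]]/(xy-a^m)$. Both rings have dimension $n+2$, so they are equal.
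\end{proof}

\section{Equivariant models}\label{equivariantsection}

\subsection{Definition and basic properties}
Fix $N\geq0$. For $-1\leq j\leq N$ let $\A_j=\Spec(R[x_0,\dots,x_j])$, so that $\A_{-1}=S$. For a scheme over $\A_0$, the superscript $\circ$ denotes the locus $x_0\neq0$. Nodal morphisms are taken relative to this locus unless we say otherwise.

Let $T$ be a split torus acting diagonally on $\A_N$. We assume that it has a one-parameter subgroup scaling $x_0$ with weight 1 and fixing the other coordinates. Let $\G_a^N$ act by $x_i\mapsto x_i+b_ix_0$ for $i\geq1$, and put $G=\G_a^N\rtimes T$. A general element of $G$ acts by
\[ x_0\mapsto\lambda_0x_0,\qquad x_i\mapsto\lambda_i(x_i+b_ix_0)\quad(i\geq1). \]
The projections $\A_j\to\A_{j-1}$ are equivariant. A subgroup of $G$ acts simply transitively on $\A_j^\circ$ over $S$. So on $\A_j^\circ$ a nonzero $G$-stable ideal comes from $R$, and is therefore invertible.

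\begin{definition}
For $j\geq0$, an \emph{equivariant model} of $\A_j$ is a normal integral $S$-scheme $Z$ of finite type, with an action of a group $G\times H$, a linearized ample line bundle, and a $G$-equivariant, $H$-invariant morphism $Z\to\A_j$, such that $[Z/H]\to\A_j$ is proper and is an isomorphism over $\A_j^\circ$.
\end{definition}

A morphism from $(Z',H')$ to $(Z,H)$ is understood to be equivariant for a projection $H'=H\times H''\to H$. Actions of smooth groups lift to normalizations. So the normalized blow-up of an equivariant model along a nonzero $G$-stable ideal of $\A_j$ is again an equivariant model.

\begin{theorem}\label{tower}
Let $Z$ be an equivariant model of $\A_j$. There are equivariant models $(Z_i,H_i)$ of $\A_i$ for $0\leq i\leq j$, a morphism $Z_j\to Z$, and nodal morphisms
\[ Z_j\to Z_{j-1}\to\dots\to Z_0 \]
over the projections. Moreover, there is a fibre product $P\to\A_j$ of blow-ups of $G$-stable ideals such that $[Z_j/H_j]$ is quasi-finite over $P\times_{\A_0}[Z_0/H_0]$.
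\end{theorem}

The rest of this section is devoted to the proof. We fix $j\geq0$ and an equivariant model $Z$ of $\A_j$. Put $Y=\A_{j-1}$ and $z=x_j$. Let $\kappa$ be the function field of $Y$ and $\Omega$ an algebraic closure of $\kappa$.

\subsection{Models of the line}
A \emph{test point} is a dominant morphism $y:\Spec(\OO_0)\to Y$ from a test ring. We write $F$ for an algebraic closure of the fraction field of $\OO_0$, $\OO$ for its ring of integers, and $\iota:\Omega\to F$ for any embedding extending $y$.

Closed discs $\D(c,r)$ with $c\in F$ and $r\in|F^*|$ are viewed as points of the analytic line. A finite set $V$ of discs containing $\D(0,1)$ determines a normal model of $\PP^1_F$, whose special components correspond to the elements of $V$. Let $C_V$ be the part of this model lying over $\A^1_{\OO}=\A_j\times_Y\Spec(\OO)$, and let $Z(y,V)$ be the normalized pullback of $Z$ to $C_V$.

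By the reduced fibre theorem \cite[Tag 09IL]{stacks}, $Z(y,V)$ is the base change of a scheme with reduced special fibre over a finite extension of $\OO_0$. In particular, its formation commutes with extension of test rings. We say that a closed point of the special fibre of $C_V$ is \emph{good} if the closed points of $Z(y,V)$ above it are toric and form a single $H$-orbit. By Lemma \ref{nodes} (i), this is insensitive to extension of test rings.

We first construct models with good points, uniformly in $y$ but without regard to $G$.

\begin{proposition}\label{line}
There are finite sets $\Sigma\subset\Omega$ and $\Lambda\subset\Omega^*$, stable under $\Aut(\Omega/\kappa)$ and with $0\in\Sigma$ and $1\in\Lambda$, that have the following property. Let $y$ be a test point. Let $V$ be a finite set of discs with centres in $\iota\Sigma$ that contains $\D(\iota a,|\iota r|)$ for all $a\in\Sigma$ and $r\in\Lambda$. Then every closed point of the special fibre of $C_V$ that is not the specialization of a point of $\iota\Sigma$ is good.
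\end{proposition}

We need three lemmata.

\begin{lemma}\label{frames}
There are a finite Galois extension $L/\kappa(z)$, finitely many finite sets $\mathcal{F}_i\subset L^*$, and $\A_j$-morphisms $s_i:\Spec(\OO(\A_j)[\mathcal{F}_i])\to Z$, such that every valuation ring of $L$ containing $\OO(\A_j)$ contains some $\mathcal{F}_i$.
\end{lemma}
\begin{proof}
Let $\mathcal{V}\supset\OO(\A_j)$ be a valuation ring of an algebraic closure of $\kappa(z)$. The stack $[Z/H]$ has a finite cover by a proper $\A_j$-scheme, and $H$-torsors over $\mathcal{V}$ are trivial. So the $\mathcal{V}$-point of $\A_j$ lifts to $Z$. We can choose a lift whose generic point is separable over $\kappa(z)$. This is clear for the trivial valuation. Otherwise it holds because the set of lifts is stable under $H(\mathcal{V})$, hence open in the generic fibre, and the separable closure is dense. Such a lift is defined over a finitely generated subring of $\mathcal{V}$ consisting of separable elements. We conclude by quasi-compactness of the space of valuation rings.
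\end{proof}

Let $D$ be the smooth projective $\Omega$-curve with function field $L\Omega$. Let $q:D\to\PP^1$ be the map given by $z$, and $\Gamma$ its Galois group. Given a test point, we suppress $\iota$ from the notation. A \emph{Gauss point} of a nonconstant function $h\in\Omega(D)$ is a point of $D_F^{\mathrm{an}}$ that $h$ maps to $\D(0,1)$.

\begin{lemma}\label{gauss}
Let $h\in\Omega(D)$ be nonconstant. There are a finite set $\Sigma_h\subset\Omega$ and, for each $a\in\Omega$, a finite set $\Lambda_{h,a}\subset\Omega^*$ such that, for every test point and every Gauss point $\xi$ of $h$, the disc $q(\xi)$ meets $\Sigma_h$ and $|z-a|(\xi)\in|\Lambda_{h,a}|$.
\end{lemma}
\begin{proof}
Choose a nontrivial relation $\sum_iP_i(z)h^i=0$, omitting zero terms, and let $\Sigma_h$ be the set of roots of the $P_i$. Suppose that the disc $q(\xi)=\D(c,r)$ misses $\Sigma_h$. Then $|P_i(z)-P_i(c)|<|P_i(c)|$ at $\xi$, whereas $|\sum_iP_i(c)h^i|=\max_i|P_i(c)|$ at $\xi$. This contradicts the relation.

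Now write the relation as $\sum_l(z-a)^l\sum_ic_{il}h^i=0$. Two of the terms indexed by $l$ have the same nonzero absolute value at $\xi$. So $|z-a|(\xi)=|c_{il}/c_{i'l'}|^{1/(l'-l)}$ for suitable indices.
\end{proof}

\begin{lemma}\label{coordinates}
There is a finite set $\mathcal{U}\subset\Omega(D)$ of nonconstant functions such that, for every test point, $D_F^{\mathrm{an}}$ has a $\Gamma$-stable semistable vertex set $V_D$ with the following properties:
\begin{enumerate}[label=\normalfont(\alph*)]
\item every vertex is a Gauss point of a member of $\mathcal{U}$
\item every connected component of $D_F^{\mathrm{an}}\setminus V_D$ is mapped isomorphically by a member of $\mathcal{U}$ onto an open disc, or onto an open annulus centred at $0$
\item $q$ is injective on every closed edge of the skeleton.
\end{enumerate}
\end{lemma}
\begin{proof}
Mark a $\Gamma$-stable set of $n\geq3$ points of $D$. This gives an $\Omega$-point of the proper stack $\overline{\mathcal{M}}_{g,n}$. Choose an \'etale cover $Q\to\overline{\mathcal{M}}_{g,n}$, with $Q$ affine, over which the universal curve is covered by finitely many Zariski open sets of two kinds.

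Those of the first kind cover the smooth locus, and each carries an \'etale map $t$ to $\A^1_Q$. Each of the second kind carries two functions $t,t'$ and a function $a\in\OO(Q)$. At each of its nodes the curve is \'etale locally $uv=a$, with $t\equiv u$ and $t'\equiv v$ modulo $(u,v)^2$. This can be arranged because the subscheme defined by $(u,v)^2$ is finite over the base, so that $u$ and $v$ are defined on it after an \'etale base change.

Our $\Omega$-point has finitely many lifts to $Q$. Let $\mathcal{U}$ consist of the resulting nonconstant functions $t$, $t'$ and $t/\sqrt{a}$ on $D$. Given a test point, the stable marked model over $\OO$ is pulled back from an $\OO$-point of $Q$ extending one of these lifts. Let $V_D$ consist of its vertices and the midpoints of its edges. This set is $\Gamma$-stable by uniqueness of the stable model. Property (c) holds because $\Gamma$ acts by isometries and never maps a midpoint to an original vertex.

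The functions of the first kind take care of the original vertices and the residue discs. At a node we have $|t-u|\leq|u|^2$ on the region $|a|^{1/2}\leq|u|<1$. So $t$ maps this region isomorphically onto $|a|^{1/2}\leq|t|<1$, and the midpoint is a Gauss point of $t/\sqrt{a}$. The same holds for $t'$ on the other half of the annulus.
\end{proof}

\begin{proof}[Proof of Proposition \ref{line}]
\emph{Choice of $\Sigma$ and $\Lambda$.} The generic fibre of $Z\to\A_j$ is an $H$-torsor. So for $\sigma\in\Gamma$ we can write $s_i=\sigma(s_i)M_{i,\sigma}$ with $M_{i,\sigma}\in H(\Omega(D))$. For each index $i$, each $t\in\mathcal{U}$ and each subgroup $\Gamma'\subset\Gamma$, form the following matrix. Its rows are indexed by $\sigma\in\Gamma'$. Its columns are the monomials in $\sigma t-t$ and the entries of $M_{i,\sigma}$, with all exponents less than $|\Gamma|$. Let $\mathcal{M}$ be the set of nonzero minors of these matrices, and let $\mathcal{F}=\bigcup_i\mathcal{F}_i$.

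Let $\Sigma$ be a finite $\Aut(\Omega/\kappa)$-stable set containing $0$, the sets $\Sigma_t$ for $t\in\mathcal{U}$, and the finite values of $z$ at the zeros and poles of the members of $\mathcal{F}\cup\mathcal{M}$. Put $\Delta=q^{-1}(\Sigma\cup\{\infty\})$. Let $\mathcal{E}$ consist of $0$ and the finite values of the members of $\mathcal{U}$ on $\Delta$. Let $\mathcal{H}$ consist of the members of $\mathcal{U}\cup\mathcal{F}$ and the functions
\[ \frac{t-e}{e'-e}\ \ (e\neq e'),\qquad\frac{f}{f'}(t-e)^k, \]
where $t\in\mathcal{U}$, $e,e'\in\mathcal{E}$, $f,f'\in\mathcal{M}$ and $|k|\leq|\Gamma|^2$. Finally, let $\Lambda$ be a finite $\Aut(\Omega/\kappa)$-stable set containing $1$ and the sets $\Lambda_{h,a}$ for all nonconstant $h\in\mathcal{H}$ and all $a\in\Sigma$.

\emph{The model of $D$.} Fix $y$ and $V$. Let $\mathcal{T}$ be the tree spanned by $\Sigma\cup\{\infty\}$ in the analytic projective line, and put $\tilde V=q^{-1}(V)$. By Lemma \ref{gauss},
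\begin{equation}\label{vertices}
\text{every Gauss point of a member of $\mathcal{H}$ that lies over $\mathcal{T}$ belongs to $\tilde V$.}
\end{equation}
Let $\mathcal{S}$ be the union of the skeleton of $V_D$ and the paths joining it to the points of $\Delta$. We claim that $\mathcal{S}=q^{-1}(\mathcal{T})$. The set $\mathcal{S}$ is connected and $\Gamma$-stable and contains $\Delta$, so it contains $q^{-1}(\mathcal{T})$. Conversely, $q(V_D)\subset\mathcal{T}$ by the choice of $\Sigma$. The map $q$ is injective on each edge. It is also injective on each of the added paths, because $\Gamma$ preserves the distance to the skeleton. So every edge and every path maps to an arc with both ends in $\mathcal{T}$, which proves the claim.

By Lemma \ref{coordinates} (b), the branch points of $\mathcal{S}$ outside $V_D$ are Gauss points of functions $(t-e)/(e'-e)$. So by \eqref{vertices}, the subset $\tilde V\subset\mathcal{S}$ contains $V_D$ and all branch points. It is therefore a semistable vertex set. The corresponding model $\mathcal{D}$ of $D_F$ is the normalization of the model of $\PP^1_F$ defined by $V$.

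\emph{Local structure.} Let $c\in C_V$ be a closed point as in the statement. Let $x\in\mathcal{D}$ be a point above $c$, with stabilizer $\Gamma_x$ and residue class $U_x$. Then $U_x$ does not meet $\Delta$. Some $t\in\mathcal{U}$ maps it isomorphically onto an open disc, or onto an open annulus with centre $e\in\mathcal{E}$. In the second case $\Gamma_x$ does not exchange the ends of $U_x$.

A function without zeros or poles on an open disc has constant absolute value. If $U_x$ is an annulus and $h\in\mathcal{H}$ has no zeros or poles on it, then $|h|\leq1$ or $|h|\geq1$ throughout $U_x$; otherwise $h$ would have a Gauss point on the core of $U_x$, contrary to \eqref{vertices}. In either case, $h$ or $1/h$ lies in $\OO_{\mathcal{D},x}$.

This applies to all members of $\mathcal{F}$. A valuation ring dominating $\OO_{\mathcal{D},x}$ contains some $\mathcal{F}_i$, so $\mathcal{F}_i\subset\OO_{\mathcal{D},x}$. Thus $s_i$ defines a morphism $\Spec(\OO_{\mathcal{D},x})\to Z$. Since $[Z/H]$ has finite diagonal and $\mathcal{D}$ is normal, $M_{i,\sigma}\in H(\OO_{\mathcal{D},x})$ for all $\sigma\in\Gamma_x$.

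Enlarge $\OO_0$ so that everything is defined over it, and let $A$ be the completed local ring at $x$. It is one of the two rings of Lemma \ref{quotient}, with $u=(t-e)/r$, where $e$ is a centre and $|r|$ the outer radius of $t(U_x)$. Put $B=A\otimes\OO_0[H]$. The morphism
\[ \Spec(B)\to Z\times_{\A_j}\Spec(A^{\Gamma_x}) \]
given by $s_ih$ is invariant for the action $\sigma h=M_{i,\sigma}h$. It is finite, because $[Z/H]$ has finite diagonal, and it is generically a Galois cover of the main component with group $\Gamma_x$. So $\Spec(B^{\Gamma_x})$ is the base change of $Z(y,V)$ to the completed local ring $A^{\Gamma_x}$ of $c$. In particular, the closed points above $c$ form a single $H$-orbit.

It remains to check the hypothesis of Lemma \ref{quotient}. We have $\xi_\sigma=(\sigma t-t)/w$, where $w=r$ for a disc and $w=t-e$ for an annulus. The $A$-module $A_1$ is spanned by the monomials in its generators with exponents less than $|\Gamma|$. The nonzero minors of the matrix of these monomials have the form $fw^{-k}$ with $f\in\mathcal{M}$ and $0\leq k\leq|\Gamma|^2$. By the above, they are totally ordered by divisibility in $A$. So among the nonzero minors of maximal size, one divides all the others. By Cramer's rule, its columns form a basis of $A_1$.
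\end{proof}

\subsection{Generic translation}
The discs in Proposition \ref{line} are not invariant under $G$. We now show that it suffices to keep those parts of a generic translate that can be seen over $F$.

\begin{proposition}\label{translate}
There is a nonzero $G$-stable ideal $J\subset\OO(\A_j)$ with the following property. For every test point $y$, the normalized blow-up of $J\OO[z]$ has the form $C_{V_0}$, and all closed points of its special fibre are good, with the possible exception, when $j=0$, of the specialization of $z=0$. If $j=0$ and $0\neq\varrho\in R$ is given, we may arrange that $\D(0,|\varrho|)\in V_0$.
\end{proposition}
\begin{proof}
Take $\Sigma$ and $\Lambda$ as in Proposition \ref{line}, adding $\varrho$ to $\Lambda$ if it is given. Let $s$ be a new variable. There are $n\geq1$ and $0\neq d\in\OO(Y)$ such that
\[ \Phi=d\prod_{a\in\Sigma}\ \prod_{r\in\Lambda\cup\{0\}}(z-a+rs)^n \]
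lies in $\OO(\A_j)[s]$. Let $J$ be the smallest $G$-stable ideal containing the coefficients of $\Phi$. It is generated by the coefficients of $\Phi(gx,s)$ with respect to the monomial basis of $\OO(G)[s]$.

Let $y$ be a test point. Let $\OO_0'$ be a test ring dominating the local ring of $G_{\OO_0}$ at the generic point of its special fibre, and let $g\in G(\OO_0')$ be the tautological point. Use primes for the objects attached to $\OO_0'$. Then $y'=gy$ is a test point; choose $\iota':\Omega\to F'$ extending it. The element $g$ maps the line over $y$ to the line over $y'$ by an affine isometry $\gamma$ preserving the unit disc, namely $\gamma(z)=\lambda_j(z+b_jx_0(y))$ if $j\geq1$ and $\gamma(z)=\lambda_0z$ if $j=0$.

For $a\in\Sigma$ put $a'=\gamma^{-1}(\iota'a)$. This element is algebraic over $F(g)$. It does not lie in $F$, except when $j=0$ and $a=0$: for $j\geq1$, this is because $y'$ does not involve $b_j$. The valuation of $F(g)$ is a Gauss valuation, so its residue field has the same transcendence degree over that of $F$ as $F(g)$ has over $F$. By Abhyankar's inequality, the same is true of $F(a')$. Hence there are $c_a\in F$ and $r_a\in|F^*|$ such that
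\[ |z-a'|=\max(|z-c_a|,r_a)\qquad\text{for all }z\in F. \]
In the exceptional case put $c_a=0$ and $r_a=0$.

For $z\in\OO$, the largest absolute value of an element of $J$ at $(y,z)$ is the Gauss norm of $\Phi(g(y,z),s)$. This equals
\[ |d(y')|\prod_{a,r}\max(|z-c_a|,r_a,|\iota'r|)^n. \]
These values determine the integral closure of $J\OO[z]$. So its normalized blow-up is $C_{V_0}$, where $V_0$ consists of those discs $\D(c_a,\max(r_a,|\iota'r|))$ that have positive radius. Over $F'$, such a disc also has centre $a'$.

Let $V$ be the union of $\gamma V_0$ and the set of discs $\D(\iota'a,|\iota'r|)$ with $a\in\Sigma$ and $r\in\Lambda$. Proposition \ref{line} applies to $y'$ and $V$, and $g$ identifies $Z(y,\gamma^{-1}V)$, formed over $\OO'$, with $Z(y',V)$. Every disc of $\gamma^{-1}V$ that is not in $V_0$ lies in one of the open discs
\[ U_a=\{|z-a'|<r_a\}. \]
The disc $U_a$ contains no $F$-point, and its boundary point $\D(c_a,r_a)$ belongs to $V_0$. So if $U_a$ lies in the unit disc, it is the residue class of a closed point of $C_{V_0}\otimes\OO'$ that does not come from a closed point of $C_{V_0}$.

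It follows that $C_{\gamma^{-1}V}\to C_{V_0}\otimes\OO'$ is an isomorphism near every point that does come from a closed point of the special fibre of $C_{V_0}$. Moreover, such a point is not the specialization of any $a'$, apart from the exceptional case $a'=0$. So it is good.
\end{proof}

\subsection{Reduced fibres}
Recall that a \emph{branchvariety} of a projective space is a geometrically reduced scheme with a finite morphism to that space. Over a noetherian base, flat families of branchvarieties with fixed Hilbert polynomial and fixed degree in each dimension form a proper Artin stack with finite diagonal \cite[Thm. 0.4]{AK}. By its construction in \emph{loc.~cit.}, it has the form $[\mathcal{B}/\GL_n]$. Here $\mathcal{B}$ classifies such families together with a basis of the sections of a fixed large power of $\OO(1)$, and is affine over a locally closed subscheme of a Hilbert scheme.

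\begin{proposition}\label{reduced}
Assume $j\geq1$. There is an equivariant model $W$ of $Y$ such that the normalized pullback of $Z$ to $W$ is flat over $W$ with geometrically reduced fibres.
\end{proposition}
\begin{proof}
Replace $Z$ by the $\G_m$-torsor of its ample bundle and $H$ by $H\times\G_m$. Then $Z$ is quasi-affine.

The subgroup $\G_a\subset G$ translating $z$ is normal, and $\A_j^\circ\to Y^\circ$ is a torsor under it. So $Z^\circ$ is the pullback of a $G$-equivariant $H$-torsor $Q\to Y^\circ$. Compactify each factor $\GL_m$ of $H$ in the projective closure of the space of $m\times m$ matrices, and let $\bar H$ be the product. Then
\[ \bar Z^\circ=(Q\times^H\bar H)\times\PP^1 \]
is a $G$-equivariant compactification of $Z^\circ$, smooth and projective over $Y^\circ$. Its boundary supports a $G$-stable ample divisor $\partial$.

Choose finitely many functions that define an immersion of $Z$ into an affine space. Choose $m$ such that $m\partial$ is very ample and $\Gamma(\bar Z^\circ,\OO(m\partial))$ contains these functions. There is a finitely generated $G$-stable $R$-submodule
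\[ E\subset\OO(Z)\cap\Gamma(\bar Z^\circ,\OO(m\partial)) \]
that contains $1$ and these functions and that generates $\Gamma(\bar Z^\circ,\OO(m\partial))$ over $\OO(Y^\circ)$. It is torsion free, hence projective. The closure $\bar Z$ of $Z$ in $\PP(E)\times Y$ restricts to $\bar Z^\circ$ over $Y^\circ$.

Now $\bar Z^\circ\to Y^\circ$ is a family of branchvarieties of $\PP(E)$. Let $[\mathcal{B}/\GL_n]$ be the corresponding stack and $W^\circ\to Y^\circ$ the $\GL_n$-torsor of bases. The morphism $W^\circ\to\mathcal{B}\times Y^\circ$ is finite and $G\times\GL_n$-equivariant. Let $W$ be the normalization of $\mathcal{B}\times Y$ in $W^\circ$. Then $[W/\GL_n]$ is finite over $[\mathcal{B}/\GL_n]\times Y$, hence proper over $Y$, and it is isomorphic to $Y$ over $Y^\circ$. The Pl\"ucker bundle provides a linearized ample bundle. So $W$ is an equivariant model.

The universal family over $W$ is flat with geometrically reduced fibres and smooth generic fibre, hence normal. It is finite and birational over the main component of $\bar Z\times_YW$. So the normalized pullback of $Z$ is an open subscheme of it.
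\end{proof}

\subsection{Proof of Theorem \ref{tower}}
We use induction on $j$, the case $j=0$ being trivial. Let $j\geq1$, let $J$ be as in Proposition \ref{translate}, and let $P'\to\A_j$ be its blow-up. Apply Proposition \ref{reduced} to the normalized blow-up of $Z$ along $J$. We obtain an equivariant model $(W,\GL_n)$ of $Y$ and a flat morphism $Z'\to W$ with geometrically reduced fibres, where $(Z',H\times\GL_n)$ is an equivariant model of $\A_j$ over $Z$.

Let $\Spec(\OO_0)\to W$ be a dominant morphism from a test ring, and $y$ the induced test point. The scheme $Z'\times_W\Spec(\OO)$ is normal. It is finite and birational over the blow-up along $J$ of the main component of $Z\times_Y\Spec(\OO)$. So it is equal to $Z(y,V_0)$. By Proposition \ref{translate} and Lemma \ref{nodes} (ii), $Z'\to W$ is nodal. By the same proposition, the fibres of $Z'\to P'\times_YW$ are finite unions of $H$-orbits.

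Apply the induction hypothesis to $W$, obtaining $Z_{j-1}\to W$ and $P''\to Y$. Put $Z_j=Z'\times_WZ_{j-1}$ and $P=P'\times_YP''$. Then $Z_j$ is nodal over $Z_{j-1}$, hence normal, and it has all the required properties.\qed

\section{Slices}\label{slicesection}

\subsection{The ambient space}\label{ambient}
Let $X$ and $U$ be as in Theorem \ref{resolution}. In the situation of Theorem \ref{semistable}, let $U$ be the smooth locus of $X/S$. After a blow-up that is trivial over $U$, we may assume that $X\setminus U$ is the support of an effective Cartier divisor $E$.

Let $\hat X\to X$ be the $\G_m^2$-torsor attached to $\OO(E)$ and an ample line bundle, and let $\hat U$ be the preimage of $U$. The scheme $\hat X$ is quasi-affine. Choose homogeneous functions $x_1,\dots,x_N$ defining an immersion of $\hat X$ into $\A^N_S$, with $x_1$ the equation of $E$. Let $c$ be the codimension of this immersion, and choose homogeneous generators of the ideal of the closure of $\hat X$. Since $\hat U$ is smooth, the $c\times c$ minors of their Jacobian matrix generate an ideal of $\OO_{\hat X}$ containing $x_1^M$ for some $M\geq1$.

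Embed $\hat X$ in $\A_N$ by setting $x_0=x_1^M$, so that $\hat X^\circ=\hat U$. Let $T=\G_m^2\times\G_m$, where the first factor acts so that this embedding is equivariant and the second scales $x_0$ alone. This defines the group $G$.

Consider a choice of $c$ of the generators, written as a column vector $f$, and of $c$ variables $x_{l_1},\dots,x_{l_c}$, such that the corresponding Jacobian matrix $\mathbf{J}$ has determinant $\delta$ that is nonzero on $\hat X$. Put $(\phi_1,\dots,\phi_c)^t=\adj(\mathbf{J})f$. The $\phi_i$ are homogeneous and vanish on $\hat X$. By Cramer's rule, on $\hat X$ every $\partial\phi_i/\partial x_l$ is a $c\times c$ minor up to sign, or is zero, and
\begin{equation}\label{cramer}
\partial\phi_i/\partial x_{l_k}=\begin{cases}\delta&\text{if }i=k\\0&\text{if }i\neq k.\end{cases}
\end{equation}
Let $\mathfrak{a}$ be the ideal generated by all $x_0^{|\alpha|}\partial^{[\alpha]}\phi_i$, where $\partial^{[\alpha]}$ runs over the divided partial derivatives in $x_1,\dots,x_N$. By Taylor's formula, it is the smallest $G$-stable ideal containing the $\phi_i$. (If $c=0$, no such ideal is needed.) The ideal $(x_0,x_1^M)$ is also $G$-stable. Let $Z$ be the normalized blow-up of $\A_N$ along the product of $(x_0,x_1^M)$ and all the ideals $\mathfrak{a}$. It is an equivariant model.

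In the next lemma, $R'$ is either $R$ or a discrete valuation ring as in Theorem \ref{semistable}.

\begin{lemma}\label{slice}
Let $Z'$ be a regular $R'$-scheme of finite type with an action of $G\times H$ and a $G$-equivariant, $H$-invariant morphism to $Z_{R'}$. Assume that $Z'^\circ$ is an $H$-torsor over $(\A_N^\circ)_{R'}$. Let $\partial\subset Z'$ be a $G$-stable normal crossings divisor. Let $Z'_X$ be the closure of $\hat U\times_{\A_N}Z'$ in $\hat X\times_{\A_N}Z'$. Then $Z'_X$ is regular and meets $\partial$ transversally. If $Z'$ is strictly semistable over $R'$, then so is $Z'_X$.
\end{lemma}
\begin{proof}
Let $\zeta\in Z'_X$. Choose an irreducible component of $Z'_X$ through $\zeta$ and a valuation of its function field centred at $\zeta$. Among the minors $\delta$, choose one of largest absolute value. Then $|\delta|\geq|x_1^M|=|x_0|>0$.

Consider the generators of the corresponding ideal $\mathfrak{a}$. Those with $\alpha=0$ vanish on our component. Those with $|\alpha|=1$ have absolute value at most $|x_0\delta|$. The others have absolute value at most $|x_0|^2\leq|x_0\delta|$. The generator $e=x_0\,\partial\phi_1/\partial x_{l_1}$ has absolute value exactly $|x_0\delta|$. Since $\mathfrak{a}\OO_{Z',\zeta}$ is principal, it is generated by $e$. In the same way, $x_0$ generates $(x_0,x_1^M)\OO_{Z',\zeta}$. So
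\[ \tau_0=\frac{x_1^M}{x_0}-1,\qquad\tau_i=\frac{\phi_i}{e}\quad(1\leq i\leq c) \]
lie in $\OO_{Z',\zeta}$. They vanish on $Z'_X$, because $x_0$ and $\mathfrak{a}$ are trivial at its generic points.

The Lie algebra of $G$ provides $R'$-linear derivations $\theta_0,\dots,\theta_c$ of $\OO_{Z'}$ that extend $x_0\,\partial/\partial x_0$ and the $x_0\,\partial/\partial x_{l_k}$. On our component, \eqref{cramer} shows that $(\theta_k\tau_i)_{1\leq i,k\leq c}$ is the identity matrix. We also have $\theta_0\tau_0=-1$ and $\theta_0\tau_i=0$ for $i\geq1$ there. So the matrix $(\theta_k\tau_i)_{0\leq i,k\leq c}$ is invertible at $\zeta$.

Work \'etale locally, with maximal ideal $\mathfrak{m}$, and let $t_1,\dots,t_r$ be equations of the branches of $\partial$. The derivations $\theta_k$ preserve the ideal $(t_1\cdots t_r)$, hence each ideal $(t_l)$. Suppose that
\[ \sum_l\alpha_lt_l+\sum_i\beta_i\tau_i\in\mathfrak{m}^2. \]
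Applying the $\theta_k$ shows that all $\beta_i$ lie in $\mathfrak{m}$, and then so do all $\alpha_l$. Thus the $t_l$ and the $\tau_i$ form part of a regular system of parameters. The regular subscheme $V(\tau_0,\dots,\tau_c)$ contains $Z'_X$, and both have codimension $c+1$. So they coincide near $\zeta$.

For the last statement, take $\partial$ to be the special fibre. The $\theta_k$ are tangent to its strata, so the $\tau_i$ have independent differentials on each stratum and cut out a smooth subscheme of it.
\end{proof}

We also need to know that toroidal modifications respect group actions.

\begin{lemma}\label{logblowup}
Let a smooth group scheme with geometrically connected fibres act on a log regular scheme, preserving the trivial locus. Then the action lifts to every log blow-up.
\end{lemma}
\begin{proof}
Let $G'$ be the group and $Z'$ the scheme. The log structure $M$ is determined by its trivial locus \cite[2.6]{niziol}, so it is equivariant. A coherent ideal of $\overline{M}$ has two pullbacks to $G'\times Z'$, both subsheaves of the pullback of $\overline{M}$. On each geometric fibre of the projection to $Z'$ they are locally constant, and they agree at the identity. So they are equal, and the ideal is stable.
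\end{proof}

\subsection{Proof of Theorem \ref{resolution}}
Apply Theorem \ref{tower} to the model $Z$ of \S\ref{ambient}, obtaining $Z_N\to\dots\to Z_0$.

We first resolve $Z_0$. The stack $[Z_0/H_0]$ is normal of dimension at most 2. So the singular locus of $Z_0$ lies in $x_0=0$ and is the preimage of finitely many closed points of the stack. Blow up the reduced singular locus, normalize, and repeat. These operations are $G\times H_0$-equivariant. At the generic points of the singular locus, which have codimension 2, they are the steps of Lipman's resolution of excellent surfaces \cite{lipman}, which terminates. The singular locus is then empty, because it is $H_0$-stable and lies over no generic point of the original one. In the same way, blowing up the locus where $x_0=0$ fails to be supported on a normal crossings divisor terminates. We obtain a regular equivariant model $Z_0'\to Z_0$ in which $x_0=0$ is supported on a normal crossings divisor.

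By Lemma \ref{nodes} (iii), $Z_N\times_{Z_0}Z_0'$ is log regular with trivial locus $x_0\neq0$. A noetherian log regular scheme is made regular by log blow-ups \cite[5.10]{niziol}, and the complement of the trivial locus is then a normal crossings divisor \cite[Prop. 5]{GL}. By Lemma \ref{logblowup}, the resulting scheme $Z'$ has an action of $G\times H_N$. So Lemma \ref{slice} applies. Put
\[ \X=[Z'_X/(H_N\times\G_m^2)]. \]
This stack is proper over $X=\hat X/\G_m^2$ and satisfies (i)--(iii).

For (iv), it suffices to find a $G$-linearized line bundle on $[Z'/H_N]$ that is ample over $\A_N$. The coarse space of $[Z_0'/H_0]$ is a normal algebraic space of dimension at most 2, proper and birational over $\A_0$. The intersection matrix of its exceptional curves is negative definite. So some divisor supported on these curves is relatively ample, and it is $G$-stable because $G$ is connected. By the last assertion of Theorem \ref{tower}, we obtain the required bundle on the quotient of $Z_N\times_{Z_0}Z'_0$ by $H_N$. The remaining steps are blow-ups of stable ideals and normalizations, so they preserve the existence of such a bundle.\qed

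\subsection{Proof of Theorem \ref{semistable}}
Let $Z_N\to\dots\to Z_0$ be as before. Since the generic fibre of $X$ lies in $U$, there is a nonzero $\varrho\in R$ that is divisible by $x_0$ on $\hat X$. Apply Proposition \ref{translate} to $Z_0$, with $j=0$ and this $\varrho$.

For $R'$ as in the theorem, let $C$ be the normalized blow-up of $(\A_0)_{R'}$ along $J$. Let $C^*\subset C$ be the complement of the closure of the point $x_0=0$ of the generic fibre; it is $G$-stable. Let $Z_0'$ be the normalized pullback of $Z_0$ to $C^*$. By the reduced fibre theorem, we can choose $R'$ so that $C$ and $Z_0'$ have geometrically reduced special fibres. The generic fibre of $Z_0'$ is an $H_0$-torsor over $\G_m$, hence smooth. By Proposition \ref{translate} and Lemma \ref{nodes} (ii), $Z_0'\to\Spec(R')$ is nodal relative to the generic point, and $[Z_0'/H_0]\to C^*$ is quasi-finite.

The function $x_0$ is invertible on the generic fibre of $Z_0'$. So by Lemma \ref{nodes} (iii), the scheme $Z''=Z_N\times_{Z_0}Z_0'$ is log smooth over $R'$ for the log structure of its special fibre, and this fibre is geometrically reduced.

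We now use the combinatorial semistable reduction theorem of \cite{KKMS}, in the form given in \cite[Thm. 1.8]{saito}: after a further finite extension of $R'$, a log blow-up $Z'$ of $Z''$ is strictly semistable. It is an isomorphism over the smooth locus of $Z''$, since the log structure has rank at most 1 there. In particular it is an isomorphism over $x_0\neq0$. By Lemma \ref{logblowup} it is equivariant. So by Lemma \ref{slice}, the stack
\[ \X=[Z'_X/(H_N\times\G_m^2)] \]
is strictly semistable, and $\X\to X_{R'}$ is an isomorphism over $U_{R'}$.

It remains to see that removing a section from $C$ has not destroyed properness. Since $\D(0,|\varrho|)\in V_0$, the function $x_0/\varrho$ is regular near that section and vanishes along it. On the other hand, $\varrho/x_0$ is regular on $\hat X$. So the closure of $\hat U_{R'}$ in $\hat X\times_{\A_0}C$ lies over $C^*$, and $\X$ is proper over $X_{R'}$. Finally, (iii) follows from the last assertion of Theorem \ref{tower} as before, because $[Z_0'/H_0]$ is quasi-finite over $C$.\qed

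\subsection{Application: $\mathbb{Q}$-factorial models}
\begin{proof}[Proof of Corollary \ref{qfactorial}]
Apply Theorem \ref{resolution} with $U$ the smooth locus, and let $X'$ be the coarse space of $\X$. It is normal, projective over $X$, and isomorphic to $X$ over $U$. The reduced preimage in $\X$ of a prime divisor of $X'$ is a Cartier divisor, because $\X$ is regular. A power of the associated line bundle descends to $X'$, together with its canonical section. This gives a Cartier divisor on $X'$ supported on the given prime divisor.
\end{proof}

\begin{remark}
The N\'eron model of an abelian variety is quasi-projective \cite[\S6.4]{BLR}. Applying Theorem \ref{resolution} to a projective closure, we see that it is an open substack of a regular proper stack with the same generic fibre, whose boundary is a normal crossings divisor. No hypothesis on the reduction is needed. Likewise, every torsor under an abelian variety has a regular proper stacky model. For torsors under abelian schemes, these can be taken to be schemes, namely the models of Raynaud studied in \cite[\S4]{GL}.
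\end{remark}

\subsection{Application: finite covers}
\begin{proof}[Proof of Corollary \ref{finitecover}]
We follow the method of Kresch and Vistoli \cite{KV}. Apply Theorem \ref{semistable} to a projective flat model of $Y$, obtaining $\X=[Z/H]$ over $R'$. Let $\mathcal{V}$ be the vector bundle on $\X$ attached to the standard representation of $H$, and let $n$ be its rank. Choose $m\geq n+\dim Y$. Let $\mathcal{P}\to\X$ be the bundle of lines in $\mathcal{V}^m\oplus\OO^m$, and let $r$ be its relative dimension. The coarse space $P$ of $\mathcal{P}$ is projective over $R'$.

Consider the open substack of $\mathcal{P}$ on which the $m$ vectors span $\mathcal{V}$ and the component in $\OO^m$ is nonzero. It has trivial stabilizers, so it is an open subscheme $P_0\subset P$, and it is smooth over $\X$. Its complement has codimension at least $m-n+1>\dim Y$ in every fibre over $\X$. Hence the special fibre of $P\setminus P_0$ has dimension less than $r$.

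Cut $P$ successively by $r$ hypersurfaces of large degree whose reductions are general; these exist after an unramified extension of $R'$. Let $\mathcal{Y}$ be the intersection. It lies in $P_0$ for dimension reasons. By Bertini's theorem, applied to the strata of the special fibre of $P_0$, it is strictly semistable.

Containing a given variety of positive dimension imposes at least $e+1$ conditions on a hypersurface of degree $e$. So for large degrees, each cut lowers the dimension of every fibre over the special fibre of $\X$ by exactly one \cite[Lemma 3.1]{KV}. Thus $\mathcal{Y}\to\X$ is finite and surjective. It is flat, because both sides are regular of the same dimension. Its generic fibre is the required cover of $Y_{K'}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AdJ} D. Abramovich and A. J. de Jong, \emph{Smoothness, semistability, and toroidal geometry}, J. Algebraic Geom. \textbf{6} (1997), 789--801.
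\bibitem{AK} V. Alexeev and A. Knutson, \emph{Complete moduli spaces of branchvarieties}, J. Reine Angew. Math. \textbf{639} (2010), 39--71; arXiv:math/0602626.
\bibitem{BPR} M. Baker, S. Payne and J. Rabinoff, \emph{On the structure of non-Archimedean analytic curves}, Contemp. Math. \textbf{605} (2013), 93--121.
\bibitem{BP} F. Bogomolov and T. Pantev, \emph{Weak Hironaka theorem}, Math. Res. Lett. \textbf{3} (1996), 299--307.
\bibitem{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron Models}, Springer, 1990.
\bibitem{CP} V. Cossart and O. Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra \textbf{529} (2019), 268--535.
\bibitem{sga3} M. Demazure and A. Grothendieck (eds.), \emph{Sch\'emas en groupes (SGA 3), tome I}, Soci\'et\'e Math\'ematique de France, 2011.
\bibitem{EHKV} D. Edidin, B. Hassett, A. Kresch and A. Vistoli, \emph{Brauer groups and quotient stacks}, Amer. J. Math. \textbf{123} (2001), 761--777.
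\bibitem{GL} O. Gabber and R. Lodh, \emph{Cohomological flatness over discrete valuation rings: numerical and logarithmic criteria}, arXiv:2403.01831.
\bibitem{hironaka} H. Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero}, Ann. of Math. \textbf{79} (1964), 109--326.
\bibitem{dJ1} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. I.H.E.S. \textbf{83} (1996), 51--93.
\bibitem{dJ2} A. J. de Jong, \emph{Families of curves and alterations}, Ann. Inst. Fourier \textbf{47} (1997), 599--621.
\bibitem{kato} K. Kato, \emph{Toric singularities}, Amer. J. Math. \textbf{116} (1994), 1073--1099.
\bibitem{KM} S. Keel and S. Mori, \emph{Quotients by groupoids}, Ann. of Math. \textbf{145} (1997), 193--213.
\bibitem{KKMS} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, \emph{Toroidal Embeddings I}, Lecture Notes in Math. 339, Springer, 1973.
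\bibitem{KL} F. Kir\'aly and W. L\"utkebohmert, \emph{Group actions of prime order on local normal rings}, Algebra Number Theory \textbf{7} (2013), 63--74.
\bibitem{KV} A. Kresch and A. Vistoli, \emph{On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map}, Bull. London Math. Soc. \textbf{36} (2004), 188--192.
\bibitem{kunnemann} K. K\"unnemann, \emph{Projective regular models for abelian varieties, semistable reduction, and the height pairing}, Duke Math. J. \textbf{95} (1998), 161--212.
\bibitem{lipman} J. Lipman, \emph{Desingularization of two-dimensional schemes}, Ann. of Math. \textbf{107} (1978), 151--207.
\bibitem{niziol} W. Nizio\l, \emph{Toric singularities: log-blow-ups and global resolutions}, J. Algebraic Geom. \textbf{15} (2006), 1--29.
\bibitem{pepin} C. P\'epin, \emph{Mod\`eles semi-factoriels et mod\`eles de N\'eron}, Math. Ann. \textbf{355} (2013), 147--185.
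\bibitem{PS} A. Perry and S. Schreieder, \emph{Resolution of singularities in large characteristic}, in: Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.
\bibitem{raynaudquotient} M. Raynaud, \emph{Passage au quotient par une relation d'\'equivalence plate}, Proceedings of a Conference on Local Fields, Springer, 1967, 78--85.
\bibitem{raynaud} M. Raynaud, \emph{Sp\'ecialisation du foncteur de Picard}, Publ. Math. I.H.E.S. \textbf{38} (1970), 27--76.
\bibitem{saito} T. Saito, \emph{Log smooth extension of a family of curves and semi-stable reduction}, J. Algebraic Geom. \textbf{13} (2004), 287--321.
\bibitem{stacks} The Stacks Project Authors, \emph{The Stacks Project}, \url{https://stacks.math.columbia.edu}.
\bibitem{temkin} M. Temkin, \emph{Altered local uniformization of Berkovich spaces}, Israel J. Math. \textbf{221} (2017), 585--603.
\end{thebibliography}

\end{document}
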